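# Soliton acceleration and ill-posedness above scaling for the gravity water waves equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional gravity water waves equations in infinite depth are ill-posed in a range of Sobolev spaces strictly above the scaling exponent: arbitrarily small smooth data become arbitrarily large in arbitrarily short time. We also prove that, on the real line, still water is unstable in every subcritical Sobolev norm of the slope and the velocity. Both results come from one mechanism. A small envelope soliton reflects long waves of a particular frequency, and the resulting radiation pressure multiplies its wave number by any prescribed factor in polynomial time.

# Chapter 1. Introduction

This paper concerns the irrotational motion of a perfect fluid with a free surface, under gravity and without surface tension. We ask whether a Sobolev norm of the data controls the same norm of the solution.

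Alazard, Burq and Zuily [4] used Strichartz estimates to solve the Cauchy problem for velocities that are not Lipschitz. They asked whether scaling is the only obstruction to going further, and they pointed out that no ill-posedness result was known. We show that for two-dimensional waves there is another obstruction.

## 1.1 The equations

The fluid occupies $\{x_2<\eta(t,x)\}$, $x\in\mathbf R$, and gravity equals $1$. Let $\psi$ be the trace of the velocity potential and $G(\eta)$ the Dirichlet–Neumann operator. Then

$$\partial_t\eta=G(\eta)\psi,\qquad \partial_t\psi+\eta+\frac12\psi_x^2-\frac12\frac{(\eta_x\psi_x+G(\eta)\psi)^2}{1+\eta_x^2}=0.\tag{1.1}$$

We write $(V,B)$ for the trace of the velocity, $\mathfrak a=1+(\partial_t+V\partial_x)B$ for the Taylor coefficient, and $U=\eta+i|D|^{1/2}\psi$. As in [4], $(\eta,\psi,V,B)$ is measured in

$$\mathcal H^s=H^{s+1/2}\times H^{s+1/2}\times H^s\times H^s.$$

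All our solutions are in $H^\infty$ and have small slope. Such solutions are unique, depend continuously on their data, and persist while a fixed high Sobolev norm stays bounded [3, 24].

## 1.2 Regularity thresholds

The scaling

$$\eta\mapsto\mu^{-1}\eta(\sqrt\mu\,t,\mu x),\qquad \psi\mapsto\mu^{-3/2}\psi(\sqrt\mu\,t,\mu x)\tag{1.2}$$

makes $s=1$ critical. Well-posedness holds for $s>3/2$ by [3], for $s>3/2-1/24$ by [4], and for $s>11/8$ by Ai [1]. Ai, Ifrim and Tataru [2] reached $s=5/4$ when a critical norm is small.

In higher dimension, Ifrim, Pineau and Tataru [16] treat data that are small in a critical norm. They come within $1/12$ derivative of scaling for three-dimensional waves, and reach every exponent above scaling in dimension four and more. Their solutions are global, with uniform Sobolev bounds, and no localization is required. For two-dimensional waves they expect a lifespan $\varepsilon^{-8}$ for data of size $\varepsilon$.

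Fewer negative results are available. The flow map is not uniformly continuous [22], as is typical of quasilinear equations even in the well-posed range. Langella, Maspero, Murgante and Terracina [19] obtained growth of high norms for periodic waves with constant vorticity, using resonances created by the vorticity. We know of no earlier norm inflation for (1.1) above scaling, and of no growth result for small data on the line.

## 1.3 Main results

**Theorem 1.1.** *There is $\sigma_0>0$ such that, for $1<s<1+\sigma_0$ and every $\delta>0$, (1.1) has a smooth solution on an interval $[0,t_*]$ with*

$$\|(\eta,\psi,V,B)(0)\|_{\mathcal H^s}\le\delta,\qquad t_*\le\delta,\qquad\|\eta(t_*)\|_{H^{s+1/2}}\ge1/\delta.$$

**Theorem 1.2.** *For every $s>1$ and $\delta>0$, (1.1) has a smooth solution on an interval $[0,t_*]$ with*

$$\|\eta_x(0)\|_{H^{s-1/2}}+\|(V,B)(0)\|_{H^s}\le\delta,\qquad\|\eta_x(t_*)\|_{H^{s-1/2}}\ge1/\delta.$$

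*If $s<5/2$, one can also require $\|U(0)\|_{L^2}\le\delta$.*

Both follow from the next statement.

**Theorem 1.3.** *There are absolute constants $M,M'$ with the following property. Let $K>1$, $r\ge1$, and let $\varepsilon$ be small. Set $k(t)=(1+\varepsilon^Mt)^{2/15}$ and define $T_1$ by $k(T_1)=K$. Then (1.1) has a smooth solution on $[0,T_1]$ with $\|\psi(0)\|_{L^2}\le\varepsilon^{-M'}$ and*

$$U=\frac{\varepsilon k^{5/2}}{\sqrt2}\operatorname{sech}\big(\varepsilon k^{9/2}(x-X(t))\big)e^{i(k(x-X(t))-\vartheta(t))}+U_{\rm long}+O_{H^r}(\varepsilon).$$

*Here $U_{\rm long}$ has spectrum in $|\xi|\le C_K\varepsilon^4$, and $\|U_{\rm long}\|_{L^2}\le C_K\varepsilon^{-1/2}$.*

*Proof of Theorems 1.1 and 1.2.* For $1/2\le\rho\le r$ we have $\||D|^\rho U\|_{L^2}^2=\varepsilon k^{2\rho+1/2}(1+o(1))$, and $\eta$ carries half of this quantity. Take $r=s+2$ and $K^{s+3/4}\gg\delta^{-2}$. Apply (1.2) with $\mu^{s-1}\varepsilon^{1/2}=\delta/C_s$. The top order norms then have the required sizes at both times.

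The initial $L^2$ norms of $\eta_x,V,B$ tend to zero with $\varepsilon$. That of $U$ is $O(\mu^{-3/2}\varepsilon^{-1/2})=O(\mu^{s-5/2})$. Finally, $t_*=O(\mu^{-1/2}\varepsilon^{-M})$ and $\|\psi(0)\|_{L^2}\le\mu^{-2}\varepsilon^{-M'}$ tend to zero when $s-1$ is small. ∎

**Remark 1.4.**

- The slope stays $O(\varepsilon)$ and the Taylor coefficient stays close to $1$.
- Theorem 1.2 shows that the uniform bounds of [16] have no two-dimensional analogue. It does not contradict an $\varepsilon^{-8}$ lifespan, and it does not assert blow-up.
- Our $\sigma_0$ is small and is not computed. We do not determine the sharp threshold.

## 1.4 Strategy of the proof

**The linearized equation.** The envelope of a wave packet obeys the focusing cubic Schrödinger equation at leading order. The mean flow correction gives its soliton an internal mode of frequency $\Omega\sim\varepsilon^2$. Free gravity waves of this frequency have wave number $\sim\varepsilon^4$. They are very weakly coupled to the soliton, but at resonance a fixed proportion of them is reflected (Chapter 3).

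The soliton therefore gains momentum while its wave action is unchanged. The ratio of these two quantities is its wave number. The long waves that supply the momentum are almost invisible in norms containing derivatives.

**The nonlinear system.** We send a very weak and very long wave train, tuned to follow the resonance (Chapter 4). We do not claim that this motion is stable. We use the freedom to choose the data to solve the linearized equation by duality (Chapter 5), and conclude by a fixed point argument (Chapter 6).

Several ideas come from elsewhere. Acceleration of solitons by radiation is known in optics [14], and resonances between wave groups and free water waves are discussed in [23]. For the birth of internal modes at a threshold, see [21]. The virial argument follows [17, 20] and uses a conjugation going back to [8]. We also use Kruskal's loop invariant [18] and Alinhac's ghost weight [6].

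## 1.5 Conventions

Set $T=\varepsilon^{-M}$ and $z=T^{-1/2}$. After $M,K,r$ we choose, in this order, a large integer $n$ (the order of all expansions), a small $\epsilon_0>0$, a large integer $s_0$, and $\varepsilon$. We put $\Lambda=\varepsilon^{-\epsilon_0}$.

Constants in $\lesssim$ are independent of $\varepsilon$. We write $A\lessapprox B$, or $A=\tilde O(B)$, if $A\lesssim\varepsilon^{-C}B$ with $C$ **absolute**, in particular independent of $M$. For large $M$, any fixed positive power of $z$ beats such a loss.

An exponent $\alpha\pm$ means $\alpha\pm c$ with $c>0$ as small as we wish. Thus $\log T$, $T^{0+}$ and $\Lambda^{C_n}$ are $O(\varepsilon^{0-})$. A term is *negligible* if it is $O(T^{-j})$, where $j$ can be made arbitrarily large by increasing $n$ and $s_0$. The letter $\chi$ denotes smooth cutoffs.

# Chapter 2. Normal form and envelope solitons

## 2.1 Admissible expressions

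Let $\omega(\xi)=|\xi|^{1/2}$ and let $H$ be the Hilbert transform, with $H\partial_x=|D|$. We identify a pair $(\eta,\psi)$ with

$$w=(|D|^{-1/4}\eta+i|D|^{1/4}\psi)/\sqrt2.$$

The symplectic form is $\sigma(f,g)=2\operatorname{Im}\int\bar fg$. A *free wave* is a solution of $(\partial_t+i\omega(D))w=0$. Set

$$\mathsf Mw=(\eta,H\eta,\psi_x,|D|\psi),\qquad|w|_\infty=\|\mathsf Mw\|_{L^\infty}.$$

An *admissible expression* is built from the components of $\mathsf Mw$ using sums, products, $\partial_x$ and $|D|$. An *admissible vector field* has $(\eta,\psi)$ components

$$\mathsf M'E=(\partial_xE_1+|D|E_2,\ E_3+HE_4)$$

with admissible $E_j$. Note that $\mathsf M\mathsf M'E$ is again admissible. The Hamiltonian field of the integral of an admissible expression is admissible. The Taylor coefficients of the water waves energy are such integrals [10].

The derivative of an admissible field is a sum of *chains*

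$$\mathsf M'R_0F_1R_1\cdots F_lR_l\mathsf M.$$

The coefficients $F_i$ are admissible expressions, and the $R_i$ are products of $\partial_x$ and $|D|$.

All frequencies will be $O(\Lambda)$. After a smooth truncation, the $R_i$ have kernels $O(\varepsilon^{0-}\langle x\rangle^{-2})$, and $\mathsf M,\mathsf M'$ have kernels $O(\varepsilon^{0-}\langle x\rangle^{-5/4})$. By Schur's test, up to a factor $\varepsilon^{0-}$:

- the $R_i$ are bounded on $\langle\varepsilon x\rangle^\alpha L^2$ for $|\alpha|<3/2$, and on $\langle\varepsilon x\rangle^{-\alpha}L^\infty$ for $0\le\alpha\le2$;
- $\mathsf M$ and $\mathsf M'$ are bounded on $L^\infty$, and on $\langle\varepsilon x\rangle^\alpha L^2$ for $|\alpha|<3/4$.

## 2.2 The normal form

From now on $a$ is the complex variable of (1.1), and $w$ is the normal form variable.

**Lemma 2.1.** *There is a formal symplectic map $w=\Psi(a)$, commuting with translations, which transforms the energy into $\mathcal E_2+\sum_{j\ge4}\mathcal E_j$. The nonlinear terms of $\Psi^{\pm1}$ are admissible fields. For $j\ge4$ the Hamiltonian field of $\mathcal E_j$ is admissible, with $\int E_3=\int E_4=0$.*

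*Proof.* We use the generator of [11, 13], $F=\frac12\int(H\eta)^2|D|\psi$. By the identity $H(2fHf)=(Hf)^2-f^2$, its derivative along free waves is $-\frac12\int\eta(\psi_x^2-(|D|\psi)^2)$. This is minus the cubic energy, so the Lie series of $-F$ gives the normal form.

The last assertion says that $\mathcal E_j$ is unchanged when constants are added, independently, to the arguments $\eta$ and $H\eta$. The original terms of degree at least three have this property, by vertical translation invariance of $G(\eta)$. Adding such constants changes the field of $F$ by a multiple of $\partial_x$. Hence the property survives Poisson brackets of $F$ with translation invariant functionals. ∎

We use two known facts about $\mathcal E_4$. First, for $w=e^{ikx}A$ with $k>0$ and $A$ of narrow spectrum [9],

$$\mathcal E_4=\int\frac{k^3}2|A|^4-\frac{k^2}2|A|^2|D||A|^2+c_k|A|^2\operatorname{Im}(\bar AA_x)+\cdots,\tag{2.1}$$

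where the omitted terms contain at least two derivatives. Second, its symbol vanishes on the resonant quartets $(4\xi,4\xi;-\xi,9\xi)$ [12, 15].

Let $\mathbf C$ be the Hamiltonian field of $\sum_{4\le j\le n+1}\mathcal E_j(\chi(D/\Lambda)w)$, with $\chi$ supported in $[-1,1]$. Until Chapter 6 we study

$$(\partial_t+i\omega(D))w=\mathbf C(w)+f,\tag{2.2}$$

with $f$ negligible.

## 2.3 Solitons

Let $\mathcal T$ be the class of functions with $\partial^jg=O(\langle Y\rangle^{-2-j+})$ for all $j$. It is stable under products, $\partial$ and $|D|$. Moreover $H$ maps its elements of mean zero into $\mathcal T$, as one sees by applying $|D|$ to a primitive.

For $(k,\lambda)$ in a compact subset of $(0,\infty)^2$, put

$$c=\omega'(k),\quad b=\tfrac18k^{-3/2},\quad\nu=\omega(k)-ck+\varepsilon^2b\lambda^2,$$
$$y=x-X,\quad Y=\varepsilon y,\quad\theta=ky-\vartheta.$$

**Proposition 2.2.** *There is a family $W=\sum_{|m|\le n}W^m(Y)e^{im\theta}$, smooth in $(\vartheta,\lambda,X,c)$, which solves (2.2) with negligible $f$ when $\dot X=c$ and $\dot\vartheta=\nu$. In the Schwartz class,*

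$$W^1=\tfrac12\varepsilon k^{-9/4}\lambda\operatorname{sech}\lambda Y+O(\varepsilon^2),\qquad W^m=O(\varepsilon^{\max(|m|,3)})\quad(m\ne0,1).$$

*Moreover $\mathsf MW^0=O(\varepsilon^4)$ in $\mathcal T$, and each $W^m(\varepsilon y)$ has spectrum in $|\xi|\le\varepsilon^{1/2}$.*

*Proof.* Expand in powers of $\varepsilon$, imposing the reversibility condition $W^m(-Y)=\overline{W^m(Y)}$. For $m\ne0,1$ each coefficient is obtained by dividing by $(\sqrt{|m|}-m)\sqrt k\ne0$.

For $m=1$ the leading equation is $bA''-b\lambda^2A+k^3A^3=0$. At later orders one inverts the operators $L_\pm$ of §3.1, on even real parts and odd imaginary parts respectively. They have no kernel there.

For $m=0$ the equations are

$$-c\eta_y-|D|\psi=\partial_yE_1+|D|E_2,\qquad\eta-c\psi_y=E_3+HE_4,$$

with $E=O(\varepsilon^4)$. Since $\partial_y=\varepsilon\partial_Y$ and $E_3,E_4$ have mean zero, they determine all four components of $\mathsf MW^0$ recursively in $\mathcal T$.

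Finally truncate the series and cut off the frequencies. ∎

Consequently an admissible expression evaluated at $W$ has its mean harmonic in $\mathcal T$, and its other harmonics are Schwartz. We write

$$\mathcal V=\mathbf C'(W),\qquad\mathcal Q=\tfrac12\mathbf C''(W),\qquad L_0=\partial_t+i\omega(D)-\mathcal V,$$

and we denote by $W_1,\dots,W_4$ the derivatives of $W$ in $\vartheta,\lambda,X,c$.

The action $N=\frac1{4\pi}\oint\sigma(W_1,W)d\vartheta$ and the momentum $P=\int\bar WDW$ satisfy

$$N=\tfrac12\varepsilon\lambda k^{-9/2}+O(\varepsilon^2),\qquad P=kN+O(\varepsilon^2).$$

The form $\sigma$ is conserved by $L_0$. Hence, up to negligible terms, $dN=\sigma(W_1,dW)$, $dP=\sigma(W_3,dW)$ and $\sigma(W_1,W_3)=0$. In particular the matrix $\sigma(W_i,W_j)$ has inverse $\tilde O(1)$.

Let $\ell_j$ be the combinations of the $\sigma(W_i,\cdot)$ that are dual to the $W_j$. Up to a negligible term, $\ell_4$ involves only $W_1$ and $W_3$. Suppose the parameters move with $\dot X=c$, and set $\gamma=\dot\vartheta-\nu$ and $\mathfrak m=|\gamma|+|\dot\lambda|+|\dot c|$. Differentiating the equation of $W$ gives

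$$L_0W_1=L_0W_3=0,\quad L_0W_2=-\nu_\lambda W_1,\quad L_0W_4=-W_3-\nu_cW_1,\tag{2.3}$$
$$\ell_3(L_0p)=\tfrac d{dt}\ell_3p-\ell_4p,\qquad\ell_4(L_0p)=\tfrac d{dt}\ell_4p.\tag{2.4}$$

These hold up to negligible terms and $\tilde O(\mathfrak m)$ times parameter derivatives of $W$, paired with $p$ in (2.4).

# Chapter 3. Reflection of long waves

In this chapter $c$ and $\lambda$ are constant, $\dot X=c$ and $\dot\vartheta=\nu$.

## 3.1 The linearized Schrödinger operator

Let $Q=\operatorname{sech}Y$, $L_+=1-\partial^2-6Q^2$ and $L_-=1-\partial^2-2Q^2$. After rescaling, the leading part of $L_0$ on the first harmonic is the equation

$$\partial_sA=iL_+A_1-L_-A_2,\qquad A=A_1+iA_2.$$

It has the threshold resonance $\mathbf f=(f_1,f_2)=(1-2Q^2,1)$, which satisfies $L_+f_1=f_2$ and $L_-f_2=f_1$. Set

$$\mathcal D_2=\partial^2+2\tanh Y\,\partial+1,\quad\mathcal D_1=\mathcal D_2+2Q^2,\quad\mathcal DA=\mathcal D_1A_1+i\mathcal D_2A_2.$$

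Direct computation gives

$$\mathcal D_2L_+=(1-\partial^2)\mathcal D_1,\qquad\mathcal D_1L_-=(1-\partial^2)\mathcal D_2,\qquad\mathcal D_1f_1=\mathcal D_2f_2=1.\tag{3.1}$$

The kernel of $\mathcal D$ is the real span of $Q'$, $Q+YQ'$, $iQ$ and $iYQ$. This is the limit of the span of the $W_j$.

## 3.2 A soliton riding on a long wave

Let $h$ be a free wave with spectrum in $|\xi|\asymp\varepsilon^4$ and elevation $\eta_h$. Its strain at the soliton is $\mathfrak s_0(t)=-(|D|\eta_h)(t,X(t))$. With $\chi$ supported in $[-1/2,1/2]$, set

$$[h]=\varepsilon^4\sup_y\langle\varepsilon^4y\rangle^{-2/3}\big||D|^{1/4}h\big|,$$
$$|\varphi|_*=\|\langle Y\rangle^{-3/2}\varphi\|_{L^2_x}+\|\langle Y\rangle^{-2/3}(\chi(D)\varphi,|D|^{-1/4}\chi(D)\varphi)\|_{L^2_x}.$$

The next lemma identifies the small coupling that remains once the soliton is allowed to be carried by $h$.

**Lemma 3.1.** *There is a real linear operator $\mathcal B$, depending on the soliton parameters, such that*

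$$|\sigma(L_0(h+\mathcal Bh)-2\dot{\mathfrak s}_0W,\varphi)|\lesssim\varepsilon^{7/2-}[h]\,|\varphi|_*.\tag{3.2}$$

*The function $\mathcal Bh$ has bounded spectrum, and its nonzero harmonics are $O(\varepsilon^{-3}[h])$ with rapid decay in $Y$. It is $\tilde O([h])$, together with its parameter derivatives, in $L^2$ and in the norm dual to $|\cdot|_*$.*

*Proof.* We work with the physical soliton $\Psi^{-1}(W)$. Solving for the potential degree by degree, we write it as $\Phi=e^{x_2|D|}\phi$, with $\phi$ of bounded spectrum. The identities below are used degree by degree, and the truncation errors are negligible. Put $\mathbf v=\nabla\Phi$, $\mathbf n=(-\eta_x,1)$ and $D_t=\partial_t+\mathbf v\cdot\nabla$.

For a variation $\zeta$ of $\eta$ and a harmonic variation $\Phi'$ of $\Phi$, the linearization of (1.1) has residual $(R_1,R_2+BR_1)$, where

$$R_1=\partial_t\zeta+\partial_x(V\zeta)-\nabla\Phi'\cdot\mathbf n,\qquad R_2=D_t\Phi'+\mathfrak a\zeta.$$

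Write $h$ as $(F_{x_2},F_t)|_{x_2=0}$, with $F$ harmonic and $F_{tt}+F_{x_2}=0$. Let $\Xi$ be the holomorphic vector field equal to $\nabla F$ on $x_2=0$, and let $\mathfrak s=\partial_x\Xi_1$. Choose

$$\zeta=\Xi\cdot\mathbf n,\qquad\Phi'=F_t+2\mathfrak s_0\Phi-\Xi\cdot\mathbf v+p.$$

Here $\Xi\cdot\mathbf v=\operatorname{Re}[(\Xi_1+i\Xi_2)(v_1-iv_2)]$, and $p$ is the real part of the positive frequency part of this bracket. Thus $\Phi'$ is harmonic and has no mode growing with depth.

We use $D_t\mathbf n+V_x\mathbf n=-(\nabla\mathbf v)\mathbf n$, $\mathfrak a\mathbf n=D_t\mathbf v+(0,1)$ and Bernoulli's law. On the surface they give

$$R_1=\big((\Xi-\nabla F)_t+2(\mathfrak s-\mathfrak s_0)\mathbf v-\nabla p\big)\cdot\mathbf n,$$
$$R_2=2\dot{\mathfrak s}_0\psi+(\Xi_2-F_{x_2}-2\mathfrak s_0\eta)-\mathbf v\cdot(\Xi-\nabla F)_t+(\mathfrak s_0-\mathfrak s)|\mathbf v|^2+D_tp.$$

By the Cauchy–Riemann equations, $\partial_{x_2}(\Xi-\nabla F)=(-2F_{xx_2},2\mathfrak s)$ on $x_2=0$. Each time derivative of the long wave gains $\varepsilon^2$, and each space derivative gains $\varepsilon^4$. Also

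$$|\mathfrak s-\mathfrak s_0|\lesssim[h]\min(\varepsilon^3\langle Y\rangle,\varepsilon^2\langle Y\rangle^{2/3}).$$

The mean harmonics of $\eta$ and $\nabla\Phi|_{x_2=0}$ are $O(\varepsilon^3)$ in $\mathcal T$. Apart from the terms containing $p$, we therefore obtain

$$(R_1,R_2+BR_1)=2\dot{\mathfrak s}_0(\eta,\psi)+O(\varepsilon^4[h]\langle Y\rangle^{-4/3+}),$$

with rapid decay on nonzero harmonics.

Only the frequencies $|\xi|\lesssim\varepsilon^4$ of $\mathbf v|_{x_2=0}$ enter $p$. This function has mean zero, so that part of it is $O(\varepsilon^{9-}\langle\varepsilon^4y\rangle^{-2+})$. Hence $\nabla p$ and $|D|^{1/4}p_t$ are $O(\varepsilon^{4-}[h])$ in $\langle Y\rangle^{-2/3}L^2$.

Define $h+\mathcal Bh$ by applying the derivative of $\Psi$ to this variation. That derivative is the identity plus chains with a localized coefficient of size $O(\varepsilon)$. This gives (3.2). The bounds on $\mathcal Bh$ are read from the formulas for $\zeta$ and $\Phi'$. ∎

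## 3.3 The resonance

For $-1/2\le\tau\le K^{15/2}$, set $k=(1+\tau)^{2/15}$ and define $\lambda_*(\tau)=k^{9/2}+O(\varepsilon)$ by $N=\varepsilon/2$. Given $\Omega\asymp\varepsilon^2$, let $\xi_\pm\sim\pm\Omega^2$ be the small roots of $\omega(\xi)-c\xi=\Omega$.

Let $\chi_f(y)$ pass from $0$ at $-\infty$ to $1$ at $+\infty$, with a Schwartz derivative of width $\varepsilon^{-5}$ and spectrum in $|\xi|\le\varepsilon^5$. Put $\chi_b=1-\chi_f$.

**Proposition 3.2.** *There is a smooth function $\Omega(\tau)$, equal to $\frac18\varepsilon^2(1+\tau)(1+o(1))$ in $C^1$ and with $\partial_\tau^j\Omega=O(\varepsilon^{-Cj})$, such that the following holds. For $\lambda=\lambda_*$ and $\dot\beta=\Omega$, the equation $L_0\mathbf e=0$ has, up to a negligible error, a solution*

$$\mathbf e=e^{-i\beta}\big[\chi_b(e^{i\xi_+y}+\mathfrak re^{i\xi_-y})+\chi_f\mathfrak te^{i\xi_+y}\big]+\mathbf e_{\rm in},\qquad\tfrac12\le|\mathfrak r|\le2,\quad|\mathfrak t|\le2,$$

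*with these properties.*

*(i) $\mathbf e_{\rm in}$ has bounded spectrum and is a finite sum of terms $g(y)e^{im\theta\pm i\beta}$. For $m=0$, $g=\tilde O(\langle y\rangle^{-1+})$. The other terms decay rapidly. The $\ell_j\mathbf e$ are negligible.*

*(ii) The increments in $\tau$ of $\mathfrak r$, $\mathfrak t$ and $\langle y\rangle^{-3/2+}\mathsf M\mathbf e\in L^2$ are $\tilde O(|\Delta\tau|+T^{-10})$.*

*(iii) On average over $(\vartheta,\beta)$, $\sigma(W_1,\mathcal Q(\mathbf e,\mathbf e))$ is negligible, and $\mathfrak f:=\sigma(W_3,\mathcal Q(\mathbf e,\mathbf e))$ is positive and $\asymp\varepsilon^2$.*

*Proof.* Seek $\mathbf e=\sum e_m^\pm(y)e^{im\theta\mp i\beta}$. This gives a Hermitian system $\mathcal P$ for $(e^+,\overline{e^-})$, whose free part has the symbols

$$p_m^\pm(\xi)=\omega(mk+\xi)-c(mk+\xi)-m\nu\mp\Omega.$$

We divide the system by $-b\lambda^2\varepsilon^2$ and, in this proof, use $Y=\varepsilon\lambda y$. We truncate $\mathcal V$ symmetrically and smoothly to $|m|\le n$ and $|\xi|\le\varepsilon^{9/10}$. Write $\Omega=b\lambda^2\varepsilon^2(1-\kappa^2)$ with $\kappa\asymp\varepsilon$. Only $p_0^+$ vanishes, at $\xi_\pm$, and we invert it with the outgoing condition.

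**Step 1: elimination of the harmonics $m\ne1$.** Write $L^2_\alpha=\langle Y\rangle^{-\alpha}L^2$ and $\varepsilon^{-2}\mathcal V=\mathsf M'\mathcal K\mathsf M$. By §2.1, $\mathcal K$ maps $L^2_{-\alpha}$ to $L^2_{2-\alpha-}$ for $1/2<\alpha<3/2$. Its blocks between $m=1$ and $m=0$ contain a Schwartz coefficient, so they map $L^2_{-3/2+}$ to $L^2_{3/2-}$.

For $m\ne1$ consider $\varepsilon^2\mathsf M(p_m^\pm)^{-1}\mathsf M'$. For $m\neq0$ it is a smooth multiplier of size $O(\varepsilon^2)$. For $m=0$, the factors $\mathsf M,\mathsf M'$ supply $|\xi|^{1/2}$. The operator is then $\varepsilon^2$ times the sum of a bounded multiplier, with bounded parameter derivatives, and of pole terms. The latter have kernels $O(\varepsilon^4)$ in $y$, whose derivatives in $\tau$ and $\kappa^2$ are $O(\varepsilon^4\langle\varepsilon^4y\rangle)$.

So these operators are $O(\varepsilon^2)$ from $L^2_{1/2+}$ to $L^2_{-1/2-}$. They are Hölder of exponent $1-$ in $(\tau,\kappa^2)$, with constant $O(\varepsilon^2)$, from $L^2_{3/2-}$ to $L^2_{-3/2+}$. A Neumann series eliminates these harmonics. It adds to the first harmonic a term of size $O(\varepsilon^2)$ from $L^2_{-1}$ to $L^2_{1-}$, with the same Hölder bound.

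**Step 2: the first harmonic.** We obtain a form $\mathfrak q$ on complex pairs $A=(A_1,A_2)$, with leading part

$$\mathfrak q_0(A)=\langle L_+A_1,A_1\rangle+\langle L_-A_2,A_2\rangle-2(1-\kappa^2)\operatorname{Re}\langle A_1,A_2\rangle.$$

We use the norm

$$\|A\|_\kappa^2=\|A'\|^2+\|A_1-A_2\|^2+\kappa^2\|A\|^2+\|\langle Y\rangle^{-1}A\|^2.$$

Fix a Schwartz function $g$ with compact spectrum and $\langle\mathbf f,g\rangle=1$.

We claim that $\mathfrak q_0+|\langle\cdot,g\rangle|^2$ is uniformly invertible. By Hardy's inequality it is a coercive form plus a localized compact one. If the claim failed, a weak limit would give $A\ne0$, of finite norm for $\kappa=0$, with $\mathfrak q_0A=-\langle A,g\rangle g$. Pairing with cutoffs of $\mathbf f$ gives $\langle A,g\rangle=0$. By (3.1), $\mathcal D_1A_1=\mathcal D_2A_2$ is then constant. The kernel of $\mathcal D$ contains no solution of frequency one, so $A$ is a multiple of $\mathbf f$. Hence $A=0$, a contradiction.

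Since $\mathfrak q-\mathfrak q_0=O(\varepsilon^{9/10})$, there is an outgoing solution $e_*$ of

$$\mathcal Pe_*=\mathfrak d\,g,\qquad\mathfrak d=1-\langle e_*,g\rangle.$$

Let $\mathbf f_\kappa$ be the multiple of $e^{-\kappa\langle Y\rangle}\mathbf f$ with $\langle\mathbf f_\kappa,g\rangle=1$. Then $\mathfrak q\mathbf f_\kappa$ and $\mathfrak q^*\mathbf f_\kappa$ are $O(\varepsilon^{1-})$ in the dual norm. Therefore, on the first harmonic,

$$\|e_*-\mathbf f_\kappa\|_\kappa\lesssim\varepsilon^{1-},\qquad\mathfrak d=\mathfrak q(\mathbf f_\kappa)+O(\varepsilon^{2-}).$$

We have $\mathfrak q_0(\mathbf f_\kappa)=4\kappa+O(\kappa^2)$. At order $\varepsilon$, the third order dispersion and the last term of (2.1) are odd under $Y\mapsto-Y$, as is their effect through the profile. They contribute nothing. The nonlocal term is computed in the Appendix, and gives

$$\mathfrak d=4\kappa+2I\varepsilon\lambda/k+O(\varepsilon^{3/2}),\qquad I<0.$$

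An increment of $\mathfrak d$ equals the increment of $\mathfrak q$ evaluated on $e_*$ and on the solution of the adjoint problem. Both are $\mathbf f_\kappa+O(\varepsilon^{0-})$ in $L^2$, while $\|\mathbf f_\kappa\|_{L^2}\asymp\varepsilon^{-1/2}$. Thus

$$\Delta\mathfrak d=(4+o(1))\Delta\kappa+O(|\Delta\tau|+T^{-10}).$$

Choose a zero of $\operatorname{Re}\mathfrak d$ for each $\tau$, and mollify at scale $\varepsilon^{20}$. This gives $\kappa(\tau)\asymp\varepsilon$ with $\kappa'=O(1)$ and $|\operatorname{Re}\mathfrak d|\lesssim\varepsilon^{20}$. It defines $\Omega$.

**Step 3: the reflection coefficient.** Normalize the plane waves $h_\pm$ of wave numbers $\xi_\pm$ to have unit flux. Their amplitudes are $\asymp\varepsilon^{3/2}$ and asymptotically equal, and $[h_\pm]\asymp\varepsilon^{13/2}$. In terms of incoming and outgoing amplitudes, the Plemelj formula gives Green's identity

$$\langle\mathcal Pe,e'\rangle-\langle e,\mathcal Pe'\rangle=\pm i\big(\mathrm{out}\cdot\overline{\mathrm{out}'}-\mathrm{in}\cdot\overline{\mathrm{in}'}\big).\tag{3.3}$$

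Let $j=(j_+,j_-)$ be the outgoing amplitudes of $e_*$. By Step 1, $j=o(1)$. Taking $e=e'=e_*$ gives $|j|^2=2|\operatorname{Im}\mathfrak d|$.

Next take $e'=h_\pm+\mathcal Bh_\pm$. The Fourier transform of $\mathcal Bh_\pm$ is continuous at $\xi_+$ and $\xi_-$, so this term carries no flux. The pairing of $e_*$ with the main term of (3.2) is proportional to $\int Qf_2=\pi$, up to $o(1)$. Hence, with the same $c_*\asymp1$ for both signs,

$$|j_\pm|=(c_*+o(1))\varepsilon^{15/2}+O(\varepsilon^{7/2}|\mathfrak d|).$$

Since $|\mathfrak d|\lesssim\varepsilon^{20}+|j|^2$, we conclude that $|j_\pm|\sim c_*\varepsilon^{15/2}$ and $|\mathfrak d|\sim c_*^2\varepsilon^{15}$.

Let $e_\sharp$ solve $\mathcal Pe_\sharp+\langle e_\sharp,g\rangle g=0$ with incoming wave $h_+$. By Steps 1 and 2 its outgoing amplitudes are $(1,0)+o(1)$. By (3.3), $|\langle e_\sharp,g\rangle|\sim|j_+|$. The function

$$e_\sharp+\mathfrak d^{-1}\langle e_\sharp,g\rangle e_*$$

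is annihilated by $\mathcal P$. Its reflected amplitude has modulus $|j_+j_-|/|\mathfrak d|+o(1)=1+o(1)$. A multiple of it is $\mathbf e$.

**Step 4: the remaining properties.** The symbols are elliptic for $|\xi|\gg\varepsilon$ and the profiles are smooth. So all $Y$-derivatives of $\mathbf e$ obey the same bounds as $\mathbf e$. Its $m$-th harmonic is $\tilde O(\varepsilon^{|m|})$. The truncation error is therefore negligible.

Since $\mathsf M\mathbf e$ is bounded, $\mathcal K\mathsf M\mathbf e=\tilde O(\langle y\rangle^{-2+})$. Subtracting the poles gives the decay for $m=0$. For $m\ne0$ the source is a Schwartz term plus decaying coefficients acting on nonzero harmonics, and iteration gives rapid decay. By (2.3) the $\ell_j\mathbf e$ solve a nilpotent linear system. They contain only nonzero time frequencies, so they are negligible. Property (ii) follows from the Hölder bounds.

For $\partial=\partial_\vartheta$ or $\partial_X$, differentiate the Hessian $\sigma(\mathcal V\mathbf e,\mathbf e)$ under a simultaneous shift of $W$ and $\mathbf e$. On average this gives

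$$\sigma(\partial W,\mathcal Q(\mathbf e,\mathbf e))=-\sigma(\partial\mathbf e,\mathcal V\mathbf e).$$

On the right, every component whose symbol does not vanish contributes zero. The component $e_0^+$ contributes zero for $\partial_\vartheta$. For $\partial_X$ it contributes the incoming minus the outgoing momentum flux. By (3.3) this is $(\xi_+-\xi_-)|\omega'(\xi_-)-c|\,|\mathfrak r|^2\asymp\varepsilon^2$. ∎

We fix a constant $K_1>2K$ larger than all frequencies in $W$, $\mathbf e$ and $\mathcal Bh$.

# Chapter 4. The approximate solution

## 4.1 Function spaces

Let $\tau=t/T$, $I=[0,T_1]$, $X=\int_0^tc$ and $\beta=\int_0^t\Omega$. These functions are now fixed. The parameters $\vartheta(t),\lambda(t)$ remain free, subject to

$$|\gamma|+|\dot\lambda|+|\lambda-\lambda_*|\le z^{9/10}.$$

Let $P_0=\chi((D-k)/\varepsilon)$ select the waves that travel with the soliton. At fixed time set

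$$|\varphi|_{\rm loc}=\|\langle Y\rangle^{-3/2}\varphi\|_{L^2}+\|\langle Y\rangle^{-1/2}(1-P_0)\varphi\|_{L^2}+T^{-2}\|\varphi\|_{L^2}.$$

On $I\times\mathbf R$ set $\|\varphi\|_\alpha=\varepsilon\|\langle Y\rangle^\alpha\varphi\|_{L^2L^2}$ and

$$\|\varphi\|_{\mathcal X}=\|\varphi\|_{L^\infty L^2}+\varepsilon\big\||\varphi|_{\rm loc}\big\|_{L^2(I)},$$
$$\|g\|_{\mathcal Y}=\inf_{g=g_1+(1-P_0)g_2+g_3}\big(\|g_1\|_{3/2}+\|g_2\|_{1/2}+\|g_3\|_{L^1L^2}\big).$$

Up to factors $\tilde O(1)$, $\mathcal X$ is the dual of $\mathcal Y$. The fixed time norm $|g|_{\mathcal Y}$ is defined in the same way, with last term $T^{1/2}\|g_3\|_{L^2}$. The norms $\mathcal X^+$ and $\mathcal Y^+$ add, respectively, $\|(\partial_t+i\omega(D))\varphi\|_{L^2L^2}$ and $\|g\|_{L^2L^2}$.

The region $|Y|>T^{10}$ is controlled by the unweighted norms. So shifting the exponent of a weight by $0\pm$ costs only $\varepsilon^{0-}$, and we do this without comment.

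From §2.1 and Proposition 2.2,

$$\|\langle Y\rangle^{1/2}(\mathcal V\varphi,\mathcal V^*\varphi)\|_{L^2}\lesssim\varepsilon^{2-}|\varphi|_{\rm loc},\qquad|\mathsf M'E|_{\mathcal Y}\lessapprox\sup\langle y\rangle^{2-}|E|.\tag{4.1}$$

Call a chain *short range* if it has one coefficient $O(\langle Y\rangle^{-3+})$ or two coefficients $O(\langle Y\rangle^{-2+})$. Such a chain is bounded from $|\cdot|_{\rm loc}$ to $|\cdot|_{\mathcal Y}$. If $h$ has spectrum in $|\xi|\le1/2$, only chains with a nonzero harmonic contribute to $P_0\mathcal Vh$. Hence

$$|\mathcal Vh|_{\mathcal Y}\lessapprox\|\langle y\rangle^{-3/2}\mathsf Mh\|_{L^2}.\tag{4.2}$$

For $v$ with spectrum in $[-\Lambda,\Lambda]$, apply the free $L^4L^\infty$ Strichartz estimate on intervals of length $T^{1/3}$ and sum the fourth powers. This gives

$$\big\||v|_\infty\big\|_{L^4(I)}\lessapprox T^{1/6}\|v\|_{\mathcal X^+},\qquad\big\||v|_\infty\big\|_{L^2(I)}\lessapprox T^{5/12}\|v\|_{\mathcal X^+}.\tag{4.3}$$

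## 4.2 Free waves

**Lemma 4.1.** *Suppose $|\omega'(\xi)-c(t)|\ge\delta$ for $t$ in an interval $J$ and $\xi$ in an interval $\Sigma\subset\mathbf R\setminus\{0\}$. A free wave $h$ with spectrum in $\Sigma$ satisfies*

$$\sup_y\|(h,|D|^{-1/4}h)(t,X+y)\|_{L^2(J)}\lesssim\delta^{-C}\|h\|_{L^2_x}.\tag{4.4}$$

*If $(\partial_t+i\omega(D))\varphi=1_\Sigma(D)(g_2+g_3)$ and $\varphi$ vanishes at an endpoint of $J$, then on $J$*

$$\|\varphi\|_{L^\infty L^2}+\|\varphi\|_{-1/2}+\||D|^{-1/4}\varphi\|_{-2/3}\lesssim\delta^{-C}\varepsilon^{0-}\big(\varepsilon^{-3/2}\|g_2\|_{1/2}+\|g_3\|_{L^1L^2}\big).\tag{4.5}$$

*Proof.* Expand the square in (4.4) with a time cutoff of scale $\delta T$. The phase is $(\xi-\xi')X(t)-(\omega(\xi)-\omega(\xi'))t$. Its derivative has modulus $\gtrsim\delta(|\xi-\xi'|+|\omega(\xi)-\omega(\xi')|)$. Two integrations by parts and Schur's test give (4.4). Near $\xi=0$ one uses $\omega$ as the variable.

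Integration in $y$ and duality give (4.5) for the Duhamel integral over a fixed time interval. Decomposing the triangle $t'<t$ dyadically, down to unit intervals, costs a factor $\log T$. ∎

We also need long waves with a prescribed trace. With $\chi_\pm$ a cutoff to $\pm\xi\asymp\varepsilon^4$, define

$$h_\pm[g]=\frac1{2\pi}\iint e^{i\xi(x-X(t'))-i\omega(\xi)(t-t')}|\omega'(\xi)-c(t')|\chi_\pm(\xi)g(t')\,d\xi\,dt'.\tag{4.6}$$

By (4.4) and its dual, its traces on the curves $x=X+y$ are $O(\|g\|_{L^2})$ in $L^2_t$. On such a curve the kernel decays rapidly for $|t-t'|\gg\varepsilon^{-2}\langle y\rangle$. Replace $X(t)-X(t')$ by $c(t)(t-t')$ and take $\omega(\xi)-c\xi$ as the variable. We obtain two facts.

- If $g$ is a superposition of $e^{-i\Omega't}$ with $\Omega'\asymp\varepsilon^2$, the trace at $y=0$ is $g+O(z\|g\|)$.
- If $g=ue^{-i\beta}$, then

$$\|h_\pm[g](t,X+y)-ge^{i\xi_\pm y}\|_{L^2(I)}\lessapprox\langle y\rangle^3(\|\dot u\|_{L^2}+z\|u\|_{L^2}).\tag{4.7}$$

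## 4.3 The driving wave

Take a partition of unity $\rho_j(t)$ on intervals of length $1/z$ centred at $T\tau_j$. From now on $\mathbf e,\mathbf e_{\rm in},\mathfrak r,\mathfrak t$ denote $\sum\rho_j(t)\times$(their value at $\tau_j$), evaluated at the current $y,\vartheta,\beta$.

Let $u(t)$ be real, and let $h^i,h^r,h^t$ have spectrum in $|\xi|\asymp\varepsilon^4$. Let $\Delta(t,y)$ bound their differences from the three plane waves in $u\mathbf e(\tau_j)$, for $t\in\operatorname{supp}\rho_j$. Then

$$L_0\big(u\mathbf e_{\rm in}+\chi_b(h^i+h^r)+\chi_fh^t\big)=\chi_b(\partial_t+i\omega)(h^i+h^r)+\chi_f(\partial_t+i\omega)h^t+R,$$
$$|R|_{\mathcal Y}\lessapprox|\dot u|+(z+|\gamma|+|\lambda-\lambda_*|)|u|+\|\langle y\rangle^{-3/2}\Delta\|_{L^2}.\tag{4.8}$$

To see this, subtract the equations satisfied by the $\mathbf e(\tau_j)$. The differences of the waves enter only through $\mathcal V$, which is bounded by (4.2), and through $[\partial_t+i\omega,\chi_f]$, which is rapidly localized on these frequencies. The other terms come from $\dot u$, $\dot\rho_j$ and the change of parameters. They are bounded using (4.1) and Proposition 3.2(i).

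Define $\alpha>0$ at the times $T\tau_j$ by the momentum balance

$$\alpha^2\mathfrak f=\frac d{dt}P(\lambda_*,c),$$

and interpolate with the $\rho_j$. Thus $\alpha\asymp\varepsilon^{-1/2}z$. Since $N(\lambda_*,c)$ is constant, Proposition 3.2(iii) gives, for $\lambda=\lambda_*$,

$$\alpha^2\operatorname{mean}_{\vartheta,\beta}\ell_4\mathcal Q(\mathbf e,\mathbf e)=\dot c+\tilde O(z^3).\tag{4.9}$$

**Proposition 4.2.** *There are $h_{\rm far}$ and $h_3$, independent of $(\vartheta,\lambda)$, such that $h_{\rm far}$ has spectrum in $|\xi|\asymp\varepsilon^4$, $h_3$ has spectrum in $|\xi|\lesssim\varepsilon^4$, and*

$$|h_{\rm far}|_\infty^2\lesssim\varepsilon/T,\quad\||D|^{1/4}h_{\rm far}\|_{L^2}^2\lesssim1/\varepsilon,\quad\|h_3\|_{L^2}\lessapprox z^2,\quad\|(h_3,\partial_th_3)\|_{L^\infty}\lessapprox z^3.$$

*The function $e=\alpha\mathbf e_{\rm in}+h_{\rm far}+h_3$ satisfies*

$$|L_0e-\mathbf C(h_{\rm far})|_{\mathcal Y}+\|\langle y\rangle^{-3/2}\mathsf M(e-\alpha\mathbf e)\|_{L^2}+\sum|\ell_je|\lessapprox z^2+z(|\gamma|+|\lambda-\lambda_*|).$$

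*Proof.* **The eikonal equation.** Solve $\partial_tS_\pm+\omega(\partial_xS_\pm)=0$ with $S_\pm=-\beta$ and $\partial_xS_\pm=\xi_\pm$ on $x=X(t)$. The ray that meets the soliton at time $t'=T\tau'$ is

$$x=X(t')+\omega'(\xi_\pm(\tau'))(t-t').$$

Its derivative in $t'$ is $\mp4\varepsilon^{-2}(1+\tau)(1+\tau')^{-2}(1+o(1))$, so there are no caustics. This is the reason for the choice of $k(t)$.

**The cubic terms.** Suppose $A$ is $\tilde O(1)$, is supported in $|x|\lessapprox T$, and has $\|\nabla_{t,x}A\|_{L^2_x}\lessapprox1$. Let $S$ be a combination of $S_+$ and $S_-$. Then

$$\|(Ae^{iS})(x-x')-Ae^{iS}e^{-ix'S_x}\|_{L^2_x}\lessapprox\min(1/z,|x'|+z|x'|^2).$$

Integrating against a kernel $O(\langle x'\rangle^{-2})$, we see that each $R_i$ acts on $Ae^{iS}$ as multiplication by its symbol at $S_x$, with error $\tilde O(1)$ in $L^2$. The same holds for multipliers that are smooth near the range of $\nabla S$.

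So, for waves of amplitude $\tilde O(z)$ with phases $S_\pm$, the nonlinearity is a sum of terms $z^3\mathsf M'(Ae^{iS})$, up to $\tilde O(z^3)$ in $L^2$. This error includes the quartic and higher terms.

**The transport equations.** The terms with $S=S_\pm$ are absorbed by solving

$$\big(\partial_t+\omega'(S_x)\partial_x+\tfrac12\partial_x(\omega'(S_x))\big)A=-iqA$$

for the amplitudes of $h^i,h^r,h^t$. Their values on $x=X(t)$ are $\alpha,\alpha\mathfrak r,\alpha\mathfrak t$, cut off outside a neighbourhood of $I$. The coefficient $q$ is linear in $|A^i|^2,|A^r|^2$ for the first two waves, and in $|A^t|^2$ for the third. It is real because $\mathbf C$ is Hamiltonian. The moduli therefore solve linear equations and are $O(\alpha)$, and the phases follow by integration.

After division by $z$, the amplitudes are Lipschitz on the scale $T$, with constant $\tilde O(1)$. Mollify them on the scale $1/z$. The usual WKB error is then $\tilde O(z^3)$ in $L^2$, and $\Delta\lessapprox z\min(1,z\langle y\rangle)$ with $u=\alpha$. After a negligible frequency truncation, put $h_{\rm far}=\chi_b(h^i+h^r)+\chi_fh^t$. This wave occupies a length $O(T\varepsilon^{-2})$, which gives its stated bounds.

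**The other phases.** The detuning $S_t+\omega(S_x)$ has modulus $\gtrsim\varepsilon^2$, except for $S=2S_\pm-S_\mp$. In that case it has a simple zero, exactly on the quartets $(4\xi,4\xi;-\xi,9\xi)$. The symbol of $\mathcal E_4$ vanishes there, so we can divide the amplitude by the detuning.

For each remaining phase we apply the space-time multiplier $(\partial_t+i\omega(D))^{-1}$, cut off to a neighbourhood of the range of $\nabla S$. It has an integrable kernel. These correctors define $h_3$.

The estimate now follows from (4.8). For $\ell_je$, note that the part of $W_j$ with frequencies $\asymp\varepsilon^4$ decays like $\langle y\rangle^{-2+}$. ∎

We put $\mathcal V_{\rm far}=\mathbf C'(h_{\rm far})$ and $L=L_0-\mathcal V_{\rm far}$. The operator $\mathcal V_{\rm far}$ has norm $O(\varepsilon^{1-}/T)$ on $L^2$ and on $\langle Y\rangle^{\pm1/2}L^2$.

## 4.4 Variations of the driving wave

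**Lemma 4.3.** *Let $h$ be a free wave with spectrum in $|\xi|\asymp\varepsilon^4$ and unit $L^2$ norm. There is $h'$, with spectrum in $|\xi|\le1/10$, such that $\|h'\|_{\mathcal X}\lessapprox1$ and*

$$\|h'\|_{-2/3}+\|(\partial_t+i\omega-\mathcal V_{\rm far})(h+h')\|_{\mathcal Y^+}\lessapprox z^{1/8}.$$

*Proof.* These frequencies all travel faster than the soliton. Given a source supported in $|y|>1/z$, solve the free equation forward in time for the part with $\xi y>0$, and backward for the part with $\xi y<0$. In both cases the rays move away from the soliton.

For a source of unit norm in $L^1L^2$, the solution is $O(\varepsilon^{0-})$ in $\mathcal X$ by (4.5). It is $\tilde O(z^{1/8})$ in $\|\cdot\|_{-2/3}$, for three reasons:

- the region $|y|>1/(2z)$ gains $z^{1/6}$ from the weight;
- the frequencies $|\xi|<z^{1/2}$ gain $z^{1/8}$ from (4.4);
- the rest is negligible by nonstationary phase.

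Apply this to $1_{|y|>1/z}\mathcal V_{\rm far}h$, keeping only frequencies $O(\varepsilon^4)$, and iterate $n$ times. Each step gains $\varepsilon^{1-}$. The discarded sources in $|y|\le1/z$ are $\tilde O(z^{1/2})$ in $L^1L^2\cap L^2L^2$, by the bound on $\|\cdot\|_{-1/2}$. ∎

We shall also *localize initial data*. Let $\chi$ be Schwartz with compact spectrum and $\chi(0)=1$, and let $C$ be a large absolute constant. The free wave with data $(1-\chi(x/T^C))v(0)$ is $O(T^{-1}\|v(0)\|)$ in the local norm, and so is its image under $L$ in $\mathcal Y^+$. This follows by commuting the cutoff with $\omega(D)$. Subtracting this wave gives a polynomial bound on $\|\langle x\rangle^{2/3}v(0)\|_{L^2}$.

For real $u\in H^1(I)$, set $\|u\|_{\mathcal U}=\|u\|_{L^2}+z^{-1/4}\|\dot u\|_{L^2}$.

**Proposition 4.4.** *There is a linear map $u\mapsto v_u$, with localized initial data, such that $\|v_u\|_{\mathcal X^+}\lessapprox\|u\|_{\mathcal U}$ and*

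$$\|Lv_u\|_{\mathcal Y^+}+\|\mathsf M(v_u-u\mathbf e)\|_{-3/2}+\sum\|\ell_jv_u\|_{L^2(I)}\lessapprox z^{1/12}\|u\|_{\mathcal U}.$$

*Proof.* Extend $u$ by reflection and a cutoff. Use (4.8) with the free waves $h_+[ue^{-i\beta}]$, $h_-[\mathfrak rue^{-i\beta}]$ and $h_+[\mathfrak tue^{-i\beta}]$. By (4.7),

$$\|\Delta(\cdot,y)\|_{L^2_t}\lessapprox\min(1,z^{1/4}\langle y\rangle^3)\|u\|_{\mathcal U},$$

which yields the factor $z^{1/12}$. Add to each wave its correction from Lemma 4.3, and localize the data. The commutator of $\mathcal V_{\rm far}$ with $\chi_f$ is localized and of size $\tilde O(1/T)$, so it is harmless. ∎

# Chapter 5. Estimates for the linearized equation

A solution that vanishes at both ends of $I$ can neither receive nor emit radiation. We show that this forces it to be small.

**Proposition 5.1.** *Suppose $\ell_j\varphi=0$ for all $j$ and $t$, $\varphi(T_1)=0$, and $\hat\varphi(0,\xi)=0$ for $|\xi|\le K_1$. Then $\|\varphi\|_{\mathcal X}\lessapprox\|L\varphi\|_{\mathcal Y}$.*

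*Proof.* Assume $\|\varphi\|_{\mathcal X}=1$ and $\|L\varphi\|_{\mathcal Y}\le\varepsilon^C$, with $C$ large and absolute. Call a quantity *small* if it is $O(\varepsilon^c)$ for some absolute $c>0$. We shall prove that $\|\varphi\|_{\mathcal X}$ is small, which is a contradiction.

**Step 1: frequencies away from the carrier.** Let $\delta$ be a sufficiently small absolute power of $\varepsilon$. Cut $I$ into $O(1/\delta)$ intervals on which $k$ varies by at most $\delta/100$.

Recall that $k$ increases. A frequency in $[k+\delta/8,K_1]$ has been transversal to the soliton at all earlier times, so we apply (4.5) from $t=0$. A frequency below $k-\delta/8$ or above $K_1$ stays transversal at all later times, so we apply (4.5) from $T_1$.

The sources satisfy $\|\mathcal V\varphi\|_{1/2}\lesssim\varepsilon^{2-}$ and $\|\mathcal V_{\rm far}\varphi\|_{L^1L^2}\lesssim\varepsilon^{1-}$. So the part of $\varphi$ with $|\xi-k|\ge\delta/4$ is small in all the norms of (4.5).

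Write $\chi((D-k)/\delta)\varphi=\varepsilon^{1/2}e^{i\theta}A(s,Y)$, with $s=\varepsilon^2t$. Then $A$ vanishes at both endpoints. Rescale $Q,L_\pm,\mathcal D$ to the width $1/\lambda_*$. Freezing the multipliers in the chains at the harmonics, we get

$$\partial_sA=b(iL_+A_1-L_-A_2)+iD\,r(D)DA-i\frac{k_s}\varepsilon YA+i\gamma'A+g_2+g_3.\tag{5.1}$$

Here $r$ is a real symbol of size $O(\delta)$ on the scale $\delta/\varepsilon$, and $\gamma'=\tilde O(z^{9/10})$ is real. The term $g_2$ is small in $\langle Y\rangle^{-1/2}L^2L^2$, and $g_3$ is small in $L^1L^2$. The latter contains the time derivative of the cutoff, which involves only the frequencies already treated.

**Step 2: testing against long waves.** Let $q=\varepsilon^{-1/2}\sigma(W,\varphi)$, extended by zero. Up to a small term, it is a nonzero multiple of $\int QA_2\,dY$. Let $\Pi$ be a smooth even multiplier in $s$, supported in $|D_s|\asymp1$ and equal to $1$ near the range of $b\lambda_*^2$.

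By (4.6), with a multiplier inserted, there is a free wave $h$ with

$$\dot{\mathfrak s}_0=\varepsilon^2\Pi^2q+\tilde O(z)\ \text{ in }L^2_s,\qquad\|[h]\|_{L^2_s}\lesssim1.$$

Put $v=h+h'+\mathcal Bh$. It has spectrum in $|\xi|\le K_1$, and $\|v\|_{\mathcal X}\lessapprox1$. Since $L$ is Hamiltonian and the boundary terms vanish,

$$\int\sigma(Lv,\varphi)dt=-\int\sigma(v,L\varphi)dt=O(\varepsilon^2).$$

By Lemmas 3.1 and 4.3 and Step 1, the left side is $2\varepsilon^{1/2}\|\Pi q\|^2_{L^2_s}+O(\varepsilon^{3/2-})$. The motion of the parameters contributes only a positive power of $z$. Thus $\Pi q$ is small.

**Step 3: the transformed unknown.** Set $Z=(\lambda_*^2+D^2)^{-5/4}\mathcal DA$. The conditions $\ell_j\varphi=0$ say that $A$ is symplectically orthogonal to $\ker\mathcal D$, up to small terms.

All solutions of $\mathcal DA=0$ decay exponentially at both ends. Solving this differential equation outward from $Y=0$ therefore recovers $A$ from $Z$ by an exponentially decaying kernel. Applying the same argument to $\langle D\rangle^{-1}A_Y$, we obtain, in $L^2_{s,Y}$,

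$$\|\langle Y\rangle^{-3/2}A\|+\|\langle Y\rangle^{-1/2}\langle D\rangle^{-1}A_Y\|\lesssim\|\langle Y\rangle^{-3/2}Z\|+\|\langle Y\rangle^{-1/2}Z_Y\|+\text{small}.\tag{5.2}$$

By (3.1), $\partial_sZ=ib(\lambda_*^2-\partial^2)Z$ up to locally small terms. Let $\bar z(s)=\int Z\chi$, where $\int\chi=1$, and let $\mathcal Z=\|\langle Y\rangle^{-1}Z_Y\|$. Then

$$\partial_s\bar z-ib\lambda_*^2\bar z=O_{L^2}(\mathcal Z)+\text{a term small in }L^1+L^2.$$

Let $\Pi_+$ be the positive frequency half of $\Pi$. The operator on the left is elliptic on the support of $1-\Pi_+$, and its coefficient varies at the rate $\tilde O(1/T)$. So $\|(1-\Pi_+)\bar z\|\lesssim\mathcal Z+$ small.

Constant values of $Z$ correspond to the resonance $\mathbf f$, which satisfies the orthogonality conditions, and $\int Qf_2\ne0$. Hence $q=c(s)\operatorname{Im}\bar z+O(\mathcal Z)+$ small, with a slowly varying factor $|c(s)|\asymp1$. Step 2 now controls $\Pi_+\bar z$, and we obtain

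$$\|Z(\cdot,0)\|_{L^2_s}\le C\mathcal Z+\text{small},\tag{5.3}$$

with $C$ independent of $\varepsilon$.

**Step 4: the virial estimate.** Let $R$ be a large constant and let $\epsilon>0$ be such that $T^\epsilon=\varepsilon^{0-}$. Define

$$\mathfrak w(Y)=\int_{-\infty}^Y(1+|Y'|/R)^{-1-\epsilon}dY'\ge0,\qquad\mathcal I=\int\mathfrak w\operatorname{Im}(\bar ZZ_Y).$$

The form $\mathcal I$ is bounded on $A\in L^2$ and vanishes at both endpoints. We examine the contribution of each term of (5.1) to $\partial_s\mathcal I$.

The first term gives $-2b\int\mathfrak w'|Z_Y|^2+\frac b2\int\mathfrak w'''|Z|^2$. On each half line we use Hardy's inequality

$$\int(R+|Y|)^{-3-\epsilon}|Z-Z(0)|^2\le\frac4{(2+\epsilon)^2}\int(R+|Y|)^{-1-\epsilon}|Z_Y|^2.$$

It bounds this contribution by $-\frac b2\int\mathfrak w'|Z_Y|^2+CR^{-1}|Z(0)|^2$.

For the term with $r$, commute it first with $\mathcal D$ and then with $\mathfrak wD+D\mathfrak w$. The commutator $[r,\mathcal D]$ is localized, and $[r,\mathfrak w]D$ is bounded by $C\delta\mathfrak w'$ in the kernel sense. The contribution is therefore $O(\delta\varepsilon^{0-})$ times the squares of the norms in (5.2). The terms $g_2,g_3$ are small. So is the term $\gamma'$, since $\mathcal D$ commutes with $i$ up to a localized operator.

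It remains to treat the acceleration term and the variation of $\lambda_*$. Up to a form bounded by $\tilde O(1)\|\langle Y\rangle^{-1/2}A\|^2$, $\mathcal I$ has the symbol $\mathfrak w(Y)\zeta(\lambda_*^2+\zeta^2)^{-1/2}$. These two effects change the symbol at the rate

$$-\mathfrak w(Y)\,\lambda_*^2(\lambda_*^2+\zeta^2)^{-3/2}\Big(\frac{k_s}\varepsilon+\zeta\frac{\partial_s\lambda_*}{\lambda_*}\Big).$$

For $|\zeta|\lesssim\delta/\varepsilon$ this is $-\mathfrak w$ times the square of a smooth symbol, so it has the favourable sign. This is why we chose $\mathfrak w\ge0$. The errors total $\tilde O(T^{-1})\|\langle Y\rangle^{-1/2}A\|^2_{L^2L^2}=\tilde O(T^{-1/3})$, by interpolation between the two parts of the norm $\mathcal X$.

Integrate in $s$ and use (5.3), with $R$ large. We find that $\iint\mathfrak w'|Z_Y|^2$ is small. By (5.2), (5.3) and Step 1, the local part of $\|\varphi\|_{\mathcal X}$ is small.

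**Step 5: the energy estimate.** It suffices to show that $|\operatorname{Re}\langle\mathcal V\varphi,\varphi\rangle|\lesssim\varepsilon^{2-}|\varphi|_{\rm loc}^2$. If either argument is $(1-P_0)\varphi$, use (4.1).

If both are $P_0\varphi$, only the antilinear part of $\mathcal V$ contributes, because its complex linear part is skew-adjoint. That part must shift the frequency by about $2k$. It therefore contains a nonzero harmonic and is short range. Integrating from $T_1$, we see that $\|\varphi\|_{L^\infty L^2}$ is small. ∎

**Corollary 5.2.** *Let $F\in\mathcal Y^+$ have spectrum in $[-\Lambda,\Lambda]$. There is $d$, with spectrum in the same interval, such that*

$$Ld-F\in\operatorname{span}(W_j),\qquad\ell_jd=0,\qquad\|d\|_{\mathcal X^+}\lessapprox\|F\|_{\mathcal Y^+}.$$

*Moreover $d(0)$ has spectrum in $|\xi|\le2K_1$, and $\|\langle x\rangle^{2/3}d(0)\|_{L^2}\le T^C\|F\|_{\mathcal Y^+}$.*

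*Proof.* Let $\pi$ be the projection onto $\bigcap\ker\ell_j$ along the $W_j$. By Proposition 5.1 and the Hahn–Banach theorem, there is $d\in\mathcal X$ with $\int\sigma(d,L\varphi)=-\int\sigma(F,\varphi)$ for all $\varphi$ as in that proposition. This means that $\pi(Ld-F)=0$ and that $\pi d(0)$ has no frequency above $K_1$.

Replace $d$ by $\pi d$, localize its data, and project again. By (2.3) this creates an error $O(z^{1/2})\|F\|_{\mathcal Y^+}$, which we remove by iteration. Differentiating $\ell_jd=0$ bounds the $\ell_j(Ld)$. The equation then gives the remaining assertions. ∎

# Chapter 6. The Cauchy problem

## 6.1 Reduction to the truncated equation

Let $\Pi_\Lambda=1_{[-\Lambda,\Lambda]}(D)$. Let $\Theta$ be the Taylor polynomial of $\Psi$ of degree $n$, with $\chi(D/\Lambda)$ applied to the arguments and the values of its nonlinear terms. On $\{|a|_\infty\le\varepsilon^{1/5}\}$ the map $\Theta-I$ is a contraction, both in $L^2$ and for $|\cdot|_\infty$.

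Given $w_0=\Pi_\Lambda w_0$ with $|w_0|_\infty\le\varepsilon^{1/2}$, let $a$ be the solution of (1.1) with data $\Theta^{-1}w_0$. Set

$$\mathfrak n(t)=\sup_{[0,t]}\big(T^{-5}\|U\|_{H^{s_0-1}}+\varepsilon^{-1/4}\||D|^{1/3}U\|_{H^{s_0/2}}\big).$$

The solution exists as long as $\mathfrak n\le2$. With $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, define

$$f[w_0]=\chi(\mathfrak n(t))\big\{(\partial_t+i\omega(D))\Theta(\Pi_\Lambda a)-\mathbf C(\Theta(\Pi_\Lambda a))\big\}.$$

This is negligible in $L^\infty L^2$, whatever $w_0$ is. Indeed, $G(\eta)\psi$ is the derivative of an analytic function of $(\eta_x,\psi_x)$ near $0$ in $H^2$ (see [7]). The terms of degree at most $n$ cancel by Lemma 2.1. The others, and the errors due to the cutoffs, are

$$O\big(T^5\Lambda^{C_n}(\varepsilon^{n/4}+\Lambda^{-s_0/2})\big).$$

The map $w_0\mapsto f[w_0]$ is continuous. If $w$ solves (2.2) with $f=f[w(0)]$, uniqueness for this ordinary differential equation gives

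$$w=\Theta(\Pi_\Lambda a)\quad\text{as long as }\mathfrak n\le1.\tag{6.1}$$

## 6.2 The fixed point

Let $\iota=10^{-3}$. Let $\mathfrak B$ be the set of $(d,u,\gamma,\lambda)$ with $d=\Pi_\Lambda d$, $\lambda(0)=\lambda_*(0)$ and

$$\|(\gamma,\dot\lambda)\|_{L^2\cap L^\infty}+\|\lambda-\lambda_*\|_{L^\infty}\le z^{1-\iota},$$
$$\|d\|_{\mathcal X}\le z^{1-2\iota},\qquad\|u\|_{\mathcal U}\le z^{1-3\iota},\qquad\|d\|_{\mathcal X^+}\le z^{1-4\iota}.$$

We also require $d(0)$ to have spectrum in $|\xi|\le2K_1$ and $\|\langle x\rangle^{2/3}d(0)\|_{L^2}\le T^C$. The phase is determined by $\dot\vartheta=\nu+\gamma$ and $\vartheta(0)=0$. Put

$$v=d+v_u,\qquad p=e+v,\qquad w=W+p.$$

**Proposition 6.1.** *For some element of $\mathfrak B$, the function $w$ solves (2.2) with $f=f[w(0)]$.*

*Proof.* Let $\mathcal N(p)=\mathbf C(W+p)-\mathbf C(W)-\mathcal Vp$, and include the negligible residual of $W$ in $f$. The equation reads

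$$L_0p+\gamma W_1+\dot\lambda W_2+\dot cW_4=\mathcal N(p)+f.\tag{6.2}$$

From an element of $\mathfrak B$ we construct a new one, $(\tilde d,\tilde u,\tilde\gamma,\tilde\lambda)$.

**Step 1: the source.** Modulo the $W_j$, equation (6.2) is $Ld=F$, where

$$F=\big(\mathcal N(p)-\mathbf C(h_{\rm far})-\mathcal V_{\rm far}v\big)-\big(L_0e-\mathbf C(h_{\rm far})\big)-Lv_u+f.$$

In the first bracket, the terms containing $W$ are $\tilde O(z^2+|v|_\infty^2)$ in $|\cdot|_{\mathcal Y}$, by (4.1). The other terms have $L^2$ norm

$$\lessapprox z(z+|v|_\infty)^2+\|v\|_{L^2}|v|_\infty(z+|v|_\infty).$$

By (4.3), the first bracket is $\tilde O(z+z^{7/6-12\iota})$ in $\mathcal Y^+$. With Propositions 4.2 and 4.4 we obtain $\|F\|_{\mathcal Y^+}\lessapprox z^{1-\iota}$.

**Step 2: the position.** By (2.4), the $\ell_3$ and $\ell_4$ components of (6.2) have the form $\dot p_3=p_4+g_3$, $\dot p_4=g_4$, where $p_j=\ell_jp$. Put $\Gamma=2\dot c/\alpha$, so that $|\Gamma|^{-1}\lessapprox1/z$. Using (4.9) and Propositions 4.2 and 4.4, we find

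$$g_3=\alpha^2(\mathfrak g+o_3)+G_3,\qquad g_4=\Gamma u+(\alpha^2+2\alpha u)o_4+G+G'.$$

Here the $o_j$ are trigonometric polynomials in $(\vartheta,\beta)$, of mean zero and of degree two in $\beta$. Their coefficients and $\mathfrak g(t)$ are $\tilde O(1)$, with derivatives $\tilde O(z)$. The remainders satisfy

$$\|G\|_{L^2}\lessapprox z^{2-2\iota},\qquad\|G'\|_{L^1\cap L^2}+\|G_3\|_{L^2}\lessapprox z^{2-8\iota}.$$

The term $G'$ consists of $\tilde O(\mathfrak m|v|_{\rm loc})$ and $\ell_4\mathcal Q(v,v)$. The latter is $\tilde O(|v|^2_{\rm loc})$, because it is a combination of $\sigma(\partial_\vartheta\mathcal V\,v,v)$ and $\sigma(\partial_X\mathcal V\,v,v)$, and these differentiated chains are short range.

We solve, for new unknowns $p_3,p_4,\tilde u$,

$$\dot p_3=p_4+g_3,\qquad\dot p_4=g_4+\Gamma(\tilde u-u).\tag{6.3}$$

The frequencies of the $o_j$ have modulus $\gtrsim\varepsilon^2$. Two integrations by parts remove these terms, and a shift of $p_4$ removes $\alpha^2\mathfrak g$. This changes $p_3,p_4$ by $\tilde O(z)$ in $H^1$ and preserves the bounds on the remainders. We are left with

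$$\dot p_3=p_4+G_3,\qquad\dot p_4=\Gamma\tilde u+G+G'.$$

Extend the remainders by zero and let $\Pi_0=\chi(z^{-1/4}D_t)$. Take

$$\tilde u=-\Gamma^{-1}\Pi_0(G+G'+\dot G_3),$$
$$p_4=-\Pi_0G_3+\partial_t^{-1}(1-\Pi_0)(G+G'),\qquad p_3=\partial_t^{-1}(p_4+G_3).$$

Since $\Pi_0$ has norm $O(z^{1/8})$ from $L^1$ to $L^2$, we get $\|\tilde u\|_{\mathcal U}\lessapprox z^{1-2\iota}$. The resulting solution of (6.3) satisfies $\|(p_3,p_4)\|_{H^1}\lessapprox z$.

**Step 3: the action.** Regard $\mathbf U=W+e$ as a function of $(t,\vartheta,\lambda)$. Let $\mathbf R(t,\vartheta,\lambda,\dot\vartheta,\dot\lambda)$ be its residual in (2.2) with $f=0$. Under the conditions

$$\sigma(\partial_\vartheta\mathbf U,v)=\sigma(\partial_\lambda\mathbf U,v)=0,\tag{6.4}$$

the pairings of (6.2) with $\partial_i\mathbf U$, for $i=\vartheta,\lambda$, read

$$\sigma(\partial_i\mathbf U,\mathbf R)=r_i:=\sigma(\partial_i\mathbf R,v)+\sigma\big(\partial_i\mathbf U,\mathbf C(\mathbf U+v)-\mathbf C(\mathbf U)-\mathbf C'(\mathbf U)v+f\big).\tag{6.5}$$

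In $r_\lambda$ we replace $\partial_\lambda\mathbf R$ by $\partial_\lambda\mathbf R+\nu_\lambda\partial_\vartheta\mathbf U$. This changes nothing under (6.4), and the new function is $\tilde O(z+\mathfrak m)$ by (2.3). Since $\mathbf R$ is a trigonometric polynomial in $\vartheta$, $\partial_\vartheta\mathbf R$ obeys the same bounds as $\mathbf R$. Thus, up to negligible terms,

$$|r_\vartheta|\lessapprox(z^{2-\iota}+\mathfrak m+|v|_\infty)|v|_{\rm loc},\qquad|r_\lambda|\lessapprox(z+\mathfrak m+|v|_\infty)|v|_{\rm loc}.$$

By (4.3),

$$\|r_\vartheta\|_{L^1}+z\|r_\lambda\|_{L^1}+\|(r_\vartheta,r_\lambda)\|_{L^2\cap L^\infty}\le z.$$

Define $(\tilde\vartheta,\tilde\lambda)$ by solving (6.5), with these right sides given and with initial value $(0,\lambda_*(0))$. We claim that $|\tilde\lambda-\lambda_*|\lessapprox z$.

For $r=0$, (6.5) defines the characteristic field $\mathbf Z$ of the pullback by $\mathbf U$ of the Poincaré–Cartan two-form of (2.2). Expanding in $e$ gives

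$$\mathbf Z=\partial_t+\nu\partial_\vartheta+z\mathbf Z_1+z^2\mathbf Z_2+\tilde O(z^3).$$

Each $\mathbf Z_j$ is a trigonometric polynomial in $(\vartheta,\beta)$, of degree at most $j$ in $\beta$. Its coefficients are smooth in $\lambda$ and have $3-j$ derivatives of size $\tilde O(1)$ in the slow time $zt$.

Since $\nu\asymp1\gg\Omega$, the operator $\nu\partial_\vartheta+\Omega\partial_\beta$ is invertible on the nonzero $\vartheta$-harmonics that occur. Two averaging steps give coordinates $(\vartheta',\lambda')=(\vartheta,\lambda)+\tilde O(z)$ in which $\mathbf Z$ is independent of $\vartheta'$, up to $\tilde O(z^3)$.

To this order $\mathbf Z$ carries the circles $\lambda'=\text{const}$ to circles of the same kind. Let $\mathcal J$ be the action of the image of such a circle under $\mathbf U$. As $\mathbf Z$ is characteristic, Stokes' formula gives

$$\mathbf Z\mathcal J=\tilde O(z^3),\qquad\mathcal J=N(\lambda,c)+\tilde O(z),\qquad\partial_\vartheta\mathcal J=\tilde O(z).$$

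Along (6.5) we therefore have $|\dot{\mathcal J}|\lessapprox z^3+|r_\vartheta|+z|r_\lambda|$. This proves the claim. Returning to (6.5), we obtain $\|(\tilde\gamma,\partial_t\tilde\lambda)\|_{L^2\cap L^\infty}\lessapprox z$.

**Step 4: conclusion.** We require $\tilde d$ to satisfy $L\tilde d-F\in\operatorname{span}(W_j)$ and, with $\tilde v=\tilde d+v_u$,

$$\ell_j(e+\tilde v)=p_j\ (j=3,4),\qquad\sigma(W_1,\tilde v)=-\sigma(\partial_\vartheta e,v),\qquad\sigma(W_2,\tilde v)=0.$$

These conditions prescribe the four functions $\ell_j\tilde d$. They are $\tilde O(z^{1-\iota})$ in $L^2\cap L^\infty$ and $\tilde O(z^{1-3\iota})$ in $H^1$. By (2.3) and Corollary 5.2, a solution exists with

$$\|\tilde d\|_{\mathcal X}\lessapprox z^{1-\iota},\qquad\|\tilde d\|_{\mathcal X^+}\lessapprox z^{1-3\iota}.$$

Each of the four size bounds defining $\mathfrak B$ has been improved by a factor $\tilde O(z^\iota)$. We now fix $M$ so large that all factors of this kind, here and above, tend to zero. The set of all possible $(\tilde d,\tilde u,\tilde\gamma,\tilde\lambda)$ in $\mathfrak B$ is then nonempty and convex.

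The set $\mathfrak B$ is convex, and it is compact and metrizable in the weak topology of $H^1(I;L^2)\times H^1\times L^2\times H^1$. Weak convergence in $\mathfrak B$ implies uniform convergence of $u,\vartheta,\lambda$, locally uniform convergence of $d$, and strong convergence of $w(0)$. The functions $\gamma,\dot\lambda$ enter the construction linearly. So our set-valued map has a closed graph, and the Kakutani–Fan–Glicksberg theorem gives a fixed point.

At a fixed point (6.4) holds, and (6.2) holds up to a defect $\sum c_jW_j$. Equation (6.3) gives $c_3=c_4=0$. Equation (6.5) then gives $c_1=c_2=0$. ∎

## 6.3 Sobolev estimates

It remains to show that $\mathfrak n<1$ on $I$. This holds at $t=0$. We work on an interval where $\mathfrak n\le1$, so that (6.1) holds, and improve the bound. By Proposition 4.2 and (4.3),

$$\int_I\big(|h_{\rm far}|_\infty+|h_3|_\infty+|v|_\infty\big)^2dt\lesssim\varepsilon.\tag{6.6}$$

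**Step 1: intermediate frequencies.** Let $P_j$ be a smooth cutoff to $|\xi|\ge(4n)^jK_1$. For $j\ge1$ we have $P_jw(0)=0$. Each term of $P_{j+1}\mathbf C(w)$ is a chain acting on $P_jw$.

If the coefficients of the chain contain $W$ or $\mathbf e_{\rm in}$, it has norm $O(\varepsilon^{2-})$ from $\|\cdot\|_{-1/2}$ to $\|\cdot\|_{1/2}$. Otherwise it is controlled by (6.6). By (4.5), each increase of $j$ gains $\varepsilon^{1/2-}$, up to the negligible forcing.

So $w$, and hence $a$, is $O(T^{-50})$ beyond some fixed frequency $K_2$. Also $\Theta^{-1}w-w=O(\varepsilon^{3/2-})$ in $L^2$, since each of its terms either contains $W$ or is $O(z^{1/2})$. Interpolating with the bound in $H^{s_0-1}$, we get

$$U=\sqrt2|D|^{1/4}(W+h_{\rm far})+O(\varepsilon)\quad\text{in }H^{2s_0/3}.\tag{6.7}$$

The second term of $\mathfrak n$ is therefore $o(1)$.

**Step 2: high frequencies.** Let $\varpi=\psi-T_B\eta$, where $T_B$ is the paraproduct. Put $\mathbf D=\partial_t+T_V\partial_x$ and $\mathsf N_s=\|(\eta,|D|^{1/2}\varpi)\|_{H^s}$.

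We use the paralinearization of Alazard and Delort [5, Introduction and Proposition 2.4.1]. Let $s-1/2>\rho>3$ with $2\rho\notin\mathbf N$. If $\|U\|_{C^\rho}+\|\eta_x\|_{L^2}$ is small, then

$$\mathbf D\eta+T_{V_x}\eta-|D|\varpi=F_1,\qquad\mathbf D\varpi+T_{\mathfrak a}\eta=F_2,\qquad\|F_j\|_{H^{s+\rho-C}}\lesssim\mathsf N_s,$$

with $C$ absolute. We take $\rho$ close to $s_0/3$. Below, $\equiv$ means equality modulo terms bounded by $\mathsf N_{3s_0/4}$. This includes the $F_j$ and the remainders of the paraproduct calculus.

Project on the frequencies $\xi\ge1$, and set

$$\zeta=T_{\mathfrak a}\eta,\qquad\mathbf Y=T_{\mathfrak a}D,\qquad\mathfrak b=\mathfrak a^{-1}(\partial_t+V\partial_x)\mathfrak a-V_x.$$

Then

$$\mathbf D\zeta\equiv\mathbf Y\varpi+T_{\mathfrak b}\zeta,\qquad\mathbf D\varpi\equiv-\zeta,\qquad[\mathbf D,\mathbf Y]\equiv T_{\mathfrak b}\mathbf Y.$$

Since $\mathfrak a=1-|D|\eta+\cdots$, the linear part of $\mathfrak b$ vanishes. Up to a negligible term, $\mathfrak b$ is a sum of admissible expressions in $w$ of degree at least two. By (6.6),

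$$|\mathfrak b|\le\varepsilon^{3/2}\langle Y\rangle^{-3/2}+b_0(t),\qquad\int b_0\,dt\le1.\tag{6.8}$$

Let $\zeta'=\mathbf Y^{s_0}\zeta$, $\varpi'=\mathbf Y^{s_0}\varpi$ and $g=\exp\int_{-\infty}^Y\langle Y'\rangle^{-3/2}dY'$. Consider

$$\mathsf E=\operatorname{Re}\langle T_{g/\mathfrak a}\zeta',\zeta'\rangle+\operatorname{Re}\langle T_gD\varpi',\varpi'\rangle+C/\varepsilon.$$

By (6.7), $\mathsf N_0^2\lesssim1/\varepsilon$. So $\mathsf E\asymp\mathsf N_{s_0}^2+1/\varepsilon$ for large $C$.

In $\dot{\mathsf E}$ the principal cross terms cancel, and the derivatives of $\mathfrak a$ and $V$ occur only through $\mathfrak b$. The weight satisfies $(\partial_t+V\partial_x)g=(V-c)\varepsilon\langle Y\rangle^{-3/2}g$. It therefore contributes a negative term of size

$$\varepsilon\|\langle Y\rangle^{-3/4}(\zeta',|D|^{1/2}\varpi')\|^2_{L^2}.$$

This absorbs the localized part of (6.8). By interpolation in weighted Sobolev spaces, it also absorbs the lower order terms such as $\langle T_{g_x}\varpi',\zeta'\rangle$, up to $C\mathsf N_0^2$. We obtain

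$$\dot{\mathsf E}\lesssim b_0\mathsf E+\mathsf N_{s_0}\mathsf N_{3s_0/4}\lesssim b_0\mathsf E+\varepsilon^{-1/8}\mathsf E^{7/8}.$$

Hence $\mathsf N_{s_0}\lesssim\varepsilon^{-1/2}T^4$, and the first term of $\mathfrak n$ is $o(1)$ as well.

**End of the proof of Theorem 1.3.** By continuity $\mathfrak n<1$ on $I$. So the solution of (1.1) exists on $I$ and satisfies (6.7). Take $s_0\ge2r$ and $U_{\rm long}=\sqrt2|D|^{1/4}h_{\rm far}$. Propositions 2.2 and 4.2, with $\lambda=k^{9/2}+O(\varepsilon)$, give the stated form of $U$.

Finally, $\hat w(0,\xi)=O(T^C)$ near $\xi=0$, because the data of $v$ are localized. The nonlinear part of $\Theta^{-1}$ has its $\psi$ component in $L^2$. Therefore $\|\psi(0)\|_{L^2}\le T^C$. ∎

# Appendix. The sign of the threshold shift

In the variables of §3.3, the nonlocal term of (2.1) adds $\varrho(|D||A|^2)A$ to $-A''+A-2|A|^2A$, with $\varrho=2\varepsilon\lambda/k$. The soliton changes by $\varrho Q_1$, where $L_+Q_1=-Q|D|Q^2$. Per unit of $\varrho$, the operators $L_+$ and $L_-$ change by

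$$-12QQ_1+|D|Q^2+2Q|D|(Q\,\cdot)\qquad\text{and}\qquad-4QQ_1+|D|Q^2.$$

The constant $I$ is the value of the corresponding form at $\mathbf f$.

We have $L_+Q=-4Q^3$, $L_+Q^3=-8Q^3+6Q^5$ and $L_+(Q+YQ')=-2Q$. Hence

$$L_+(8Q^3-12Q-8YQ')=12Qf_1^2+4Q.$$

Moreover $Qf_1=Q''$, and $\int Y(Q^2)'|D|Q^2=0$ by the scale invariance of $\dot H^{1/2}$. Therefore

$$I=\langle|D|Q^2,12Q^4-16Q^2\rangle+2\langle|D|Q'',Q''\rangle.$$

Now $12Q^4-16Q^2=-2(Q^2)''-8Q^2$. The Fourier transforms of $Q$ and $Q^2$ are $\pi/\cosh(\pi\xi/2)$ and $\pi\xi/\sinh(\pi\xi/2)$. Thus

$$I=\pi\int_0^\infty\Big(\frac{2\xi^5-8\xi^3}{\sinh^2(\pi\xi/2)}+\frac{2\xi^5}{\cosh^2(\pi\xi/2)}\Big)d\xi=\frac{12}{\pi^5}\big(155\zeta(5)-16\pi^2\zeta(3)\big).$$

Since $\zeta(5)<1.04$ and $\zeta(3)>1.2$, we have $I<0$.
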